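\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemme}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[te]{Remark}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\m}{^{-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bbF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Finitely presented simple sharply 2-transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite sharply 2-transitive group which is finitely presented, simple, 2-generated and has Kazhdan's property (T). Every finitely generated group with solvable word problem embeds in such a group. We also obtain infinite finitely generated sharply 2-transitive groups in every prime characteristic, from near-fields with finitely generated multiplicative group.
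\end{abstract}

\section{Introduction}

A group is \emph{sharply $2$-transitive} if it acts on a set with at least two points so that the induced action on ordered pairs of distinct points is free and transitive. The basic example is the affine group $K^*\ltimes K$ of a field, or more generally of a near-field $K$. Such examples are called \emph{nearly affine}, or \emph{split}. The action has \emph{characteristic $2$} if involutions fix no point. Otherwise all products of two distinct involutions have the same order, an odd prime $p$ or infinity, and the characteristic is $p$ or $0$ accordingly.

By a theorem of Zassenhaus, the finite examples are nearly affine. Groups that are not were found in characteristic 2 by Rips, Segev and Tent \cite{RST}, in characteristic 0 by Rips and Tent \cite{RT}, and in large prime characteristic by Amelio, Andr\'e and Tent \cite{AAT}. Simple examples first appeared in \cite{AT}. Andr\'e and Guirardel \cite{AG} then constructed an infinite one which is simple, 2-generated and has property (T).

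Their group is the limit of an infinite sequence of small cancellation quotients, and the method gives no finite presentation. Finitely presented non-split examples were obtained later by de la Nuez Gonz\'alez and Sullivan \cite{NS}, but these are virtually free, so they are not simple and do not have property (T). We show that all these properties can hold together.

\begin{te}\label{thm_fp}
There is an infinite sharply 2-transitive group which is finitely presented, simple, 2-generated and has property (T).
\end{te}

A finitely presented simple group has solvable word problem, and so do its finitely generated subgroups. This is the only restriction on those subgroups.

\begin{te}\label{thm_embed}
A finitely generated group has solvable word problem if and only if it embeds in a group with all the properties listed in Theorem \ref{thm_fp}.
\end{te}

The existence of some finitely presented simple overgroup is the Boone--Higman conjecture, recently proved in \cite{OAI} by means of twisted Brin--Thompson groups. Our proof does not use that result. For embeddings into finitely presented groups with property (T), without simplicity, see \cite{CK}.

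The point stabilizer can be prescribed (Theorem \ref{thm_main}). In the language of near-domains \cite{Ker}, this gives the following.

\begin{co}
There is a near-domain whose multiplicative group is free of rank $2$ and whose affine group is finitely presented and simple.
\end{co}

We also consider the other characteristics. The groups of \cite{AG} have characteristic 0, and the groups above have characteristic 2. In characteristic 3 every example is nearly affine \cite{Ker}, so a finitely generated one requires a near-field with finitely generated multiplicative group. We know of no infinite near-field of this kind in the literature.

\begin{te}\label{thm_nearfield}
For every prime $p$, there is a near-field of characteristic $p$ with multiplicative group $\bbF_p^*\times F_2$, where $F_2$ is free of rank $2$. Together with \cite{AG}, this gives infinite finitely generated sharply 2-transitive groups in every characteristic.
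\end{te}

\begin{rque}
We obtain finite presentability only in characteristic 2. The group of \cite{AG} can also be made to have four conjugacy classes, and we do not know whether a finitely presented example can have finitely many.
\end{rque}

To prove Theorem \ref{thm_fp}, we fix a finitely presented group $M$ in which every program can impose relations on a subgroup of its own. One particular program chooses relators one at a time, and makes each of them follow from relations of $M$. At each stage it assumes that it will never produce another output. Under this assumption the group being built satisfies a linear isoperimetric inequality relative to $M$ and the point stabilizer, and the next relator can be found. So the assumption refutes itself. As in Rosser's incompleteness argument, the program also stops if it detects a collapse, and it follows that no collapse occurs.

The steps that produce 2-transitivity are those of \cite{RST}. The group $M$ comes from Higman's rope trick \cite{Hig} and the idea of ``noise'' from Wagner's malnormal embedding theorem \cite{Wag}. A different self-referential construction, for monoids, appears in \cite{OAI}.

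\section{Isoperimetric inequalities}

Presentations may be infinite, but their relators have bounded length, usually denoted by $\rho$. When a group is listed among the generators, each of its elements is a letter. Its \emph{table}, the set of trivial words of length at most 3 in these letters, is then included among the relators. A presentation is \emph{linear}, with constant $C\ge1$, if every trivial word $w$ has area at most $C|w|$.

\subsection{From local to global}

The next lemma is a form of Gromov's local-to-global principle (see \cite{Pap}).

\begin{lemme}\label{lem_local}
From $\rho$ and $C$ one can compute $n_0$ with the following property. If $\mathrm{Area}(w)\le C|w|$ for all trivial words of area at most $n_0$, then the presentation is linear with constant $2C$.
\end{lemme}

\begin{proof}
By the planar separator theorem \cite{LT}, one can compute $k$ such that any planar graph with $n$ vertices, all of degree at most $\rho$, breaks into components with at most $k$ vertices after removing at most $n/4C$ edges. Put $n_0=k+2C\rho k$.

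Let $w$ be a word of least area $n$ with $n>2C|w|$, and apply this to the dual graph of a minimal diagram for $w$. Each component gives a connected union of at most $k$ closed faces. Its holes have total perimeter at most $\rho k$ and area less than $n$, so they contain at most $2C\rho k$ faces. Filling them gives a simply connected subdiagram with at most $n_0$ faces, to which the hypothesis applies.

Any two of these subdiagrams are nested or share no face. Each of their boundary edges lies on the boundary of the diagram or is dual to a removed edge. Summing over the maximal ones gives $n\le C(|w|+n/2C)$, a contradiction.
\end{proof}

\subsection{The weight test}

Let $\cR$ be a set of cyclically reduced words of lengths between $2$ and $\rho$ in a free product $*_iG_i$. Join spaces $K(G_i,1)$ to a base point by segments, and attach a 2-cell for each relator. A null-homotopy of a word $w$, made transverse to the 2-cells and to the midpoints of the segments, gives a \emph{picture} with boundary label $w$. This is a system of disjoint discs, labelled by elements of $\cR^{\pm1}$, and of disjoint arcs.

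A disc labelled $r$ has $2|r|$ arc ends, and its corners are alternately blank and labelled by the letters of $r$. The corners of a region are all blank or all in one $G_i$. In the second case their product is trivial if the region is simply connected. A picture is \emph{minimal} if it has as few discs as its boundary label allows. We use the following version of the weight test (see \cite{BP}).

\begin{lemme}\label{lem_weight}
Give each letter of each relator a weight in $[0,1]$. Suppose that for some $\eta>0$:
\begin{enumerate}
\item the sum of $1-\mathrm{weight}$ over each relator is at least $2+\eta$;
\item in a minimal picture, every simply connected region that has lettered corners and misses the boundary has total weight at least $2$.
\end{enumerate}
Then the $G_i$ embed in the quotient, and $\grp{\bigsqcup G_i\mid\text{tables},\cR}$ is linear with a constant computable from $\rho$ and $\eta$.
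\end{lemme}

\begin{proof}
Take a minimal picture with $n$ discs for a word of length $\ell$, and discard closed arcs that enclose nothing. Give blank corners weight 1. A blank region has at least two corners because relators are cyclically reduced. Regard the outside as one more disc, whose $2\ell$ corners have weight 2.

For a component of the union of discs and arcs, Euler's formula reads $V-E+F=2$. Bound the contribution of a region by half its weight, and distribute it among its corners. A disc labelled $r$ then contributes $1-|r|$ plus half the weight of its corners, which is at most $-\eta/2$. An innermost component missing the boundary has only one region to which the bound may not apply, and would give $2\le1$. So the picture is connected, and $2\le 1+\ell-n\eta/2$.

For $\ell=1$ we get $n=0$, so the factors embed. In general there are $O(\ell)$ corners, and a region with $d$ corners can be filled with at most $d$ faces from a table.
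\end{proof}

\section{Fine Higman embeddings}

\subsection{Fine subgroups}

Let $N\subset M$ be groups. An \emph{equation} is a word in elements of $M$ and unknowns, where each unknown occurs exactly once. A \emph{solution} assigns elements of $N$ to the unknowns so that the word becomes trivial. It then labels a closed path in $M$, and the edge of each unknown lies in a left coset of $N$. An unknown is \emph{isolated} in the solution if no other unknown lies in the same coset.

\begin{de}
The subgroup $N$ is \emph{fine} if, for each equation and each unknown $x$, only finitely many values of $x$ occur in solutions where $x$ is isolated. It is \emph{effectively fine} if $M$ has solvable word problem and one can compute a finite subset of $N$ containing these values.
\end{de}

The name is borrowed from Bowditch's fine graphs. The equation $xgyg\m$ shows that $N\cap gNg\m$ is finite if $N$ is fine and $g\notin N$. The next lemma is essentially \cite[Lemma 2.27]{Osi}.

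\begin{lemme}\label{lem_osin}
Suppose that $M$ has a linear presentation in which the subgroup $N$ is listed among the generators, and that only finitely many letters of $N$ occur in relators outside its table. Then $N$ is fine, and effectively so if $M$ has solvable word problem.
\end{lemme}

\begin{proof}
Take a diagram with at most $C\ell$ faces for a solution, where $\ell$ is the length of the equation. Let $x$ be isolated. Consider the union of the edge of $x$ with all faces reached from it by chains of adjacent faces from the table of $N$. Its vertices lie in one coset of $N$. The endpoints of $x$ are joined, in the boundary of this union, by edges that lie on other relators or on coefficients of the equation. So $x$ is a product of at most $(\rho C+1)\ell$ elements of a fixed finite set.
\end{proof}

\begin{lemme}\label{lem_trans}
If $N'$ is effectively fine in $N$, and $N$ is effectively fine in $M$, then $N'$ is effectively fine in $M$.
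\end{lemme}

\begin{proof}
Let $x$ be isolated in a solution in $N'$. Cut the cyclic word at all unknowns that lie in the same coset of $N$ as $x$. Each intermediate subword $u$ has a value $y\in N$, and $y\m$ is isolated with respect to $N$ in the equation $y\m u$. So $y$ lies in a computable finite set. Replacing the subwords by their values leaves one of finitely many equations over $N$, in which $x$ is still isolated.
\end{proof}

\begin{lemme}\label{lem_amalgam}
Let $N$ be effectively fine in $L$, and consider a computably given amalgam $L*_CK$. Let $\pi:L\to Q$ be a computable homomorphism, trivial on $N$ and injective on $C$. Suppose that $K$ and $Q$ have solvable word problem, and that membership is decidable for $C\subset K$ and $\pi(C)\subset Q$. Then $N$ is effectively fine in $L*_CK$.
\end{lemme}

\begin{proof}
An element of $L$ lies in $C$ if and only if its image lies in $\pi(C)$ and it equals the corresponding element of $C$. So the amalgam has solvable word problem.

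Write the coefficients of an equation in letters from $L$ and $K\setminus C$, and induct on the number of letters of the second kind. If there are none, the equation is over $L$. Otherwise, by the normal form theorem, a solution exists only if there are at least two, and then some subword $u$ between two cyclically consecutive ones has a value $c\in C$. Since $\pi(u)$ does not depend on the unknowns, $c$ can be computed from $u$.

The solution thus splits into solutions of $uc\m$ and of the equation in which $u$ is replaced by $c$. The latter has fewer letters from $K\setminus C$ once the two neighbours of $c$ are multiplied with it. An isolated unknown remains isolated in the equation that contains it.
\end{proof}

In particular, a free factor of a group with solvable word problem is effectively fine.

\subsection{The embedding}

We use two published theorems.
\begin{itemize}
\item A finitely generated group with solvable word problem embeds without distortion in a finitely presented group with solvable word problem \cite[Theorem 1.1]{BORS}. Membership in its image is then decidable.
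\item It is decidable whether a finite system of equations over a free group has a solution in a given finitely generated subgroup. This is a case of \cite{DGH}.
\end{itemize}

\begin{te}\label{thm_higman}
Let $(N_e)$ be a sequence of finitely generated groups with uniformly solvable word problem. There is a finitely presented group $M$ with solvable word problem in which all the $N_e$ embed as effectively fine subgroups, the embeddings and algorithms being uniform in $e$.
\end{te}

\begin{proof}
\emph{Step 1: finitely many generators.} Let $x_1,x_2,\dots$ list the generators of all the $N_e$. Amalgamate $(*_eN_e)*F(b,c)$ with $F(b',c')$ by the relations $x_jc^{-j}bc^j=c'^{-j}b'c'^j$. The result $N'$ is generated by $b,c,b',c'$. By Lemma \ref{lem_amalgam}, applied to the projection onto $F(b,c)$, the $N_e$ are uniformly effectively fine in $N'$.

Write each of these four generators, and each of their inverses, as a product of 20 new letters. Let $\cA$ be the set of new letters. We obtain a group $N=\grp{\cA\mid\cP}$, where $\cP$ consists of positive words, and $N$ is the free product of $N'$ with a free group. Its Cayley graph is a tree-like union of subdivided Cayley graphs of $N'$, so it has girth at least 20. By Lemma \ref{lem_trans}, it suffices to embed $N$ as an effectively fine subgroup.

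\medskip
\emph{Step 2: noise.} Let $\Phi=F(f_1,f_2,f_3)$. Let $\Theta$ be free on letters $\theta_y$, where $y\in\cA\cup\{f_i^{\pm1}\}$. Fix an embedding $\nu:\Theta\to F(f_1,f_2)$, and let $\nu_a$, for $a\in\cA$, be its conjugates by distinct powers of $f_3$. Put $W=\Theta\times\Phi$ and
\[
E=\grp{W,\cA\mid \theta\m a\theta=\nu_a(\theta)a\quad(a\in\cA,\ \theta\in\Theta)},\qquad \bar E=E/\ncl{\cP}.
\]
The group $E$ is finitely presented, since $\theta$ need only range over a basis. Let $\pi$ be the retraction of $E$ or $\bar E$ onto $\Theta$ that kills $\cA$ and $\Phi$. Define a section $\sigma:\Theta\to E$ of $\pi$ by $\sigma(\theta_y)=\theta_yy\m$.

We claim that every word $w$ in the alphabet $\cA\cup\{f_i^{\pm1}\}$ satisfies
\begin{equation}\label{eq_noise}
w=\theta\sigma(\theta)\m\ \text{ in $E$, for some }\theta\in\Theta.
\end{equation}
Write $w=w'y$. Then $\theta_y\m w\,\sigma(\theta_y)$ equals $\theta_y\m w'\theta_y$ if $y\in\Phi$, and $(\theta_y\m w'\theta_y)\nu_y(\theta_y)$ if $y\in\cA$. Conjugation by $\theta_y$ only inserts letters of $\Phi$ in front of letters of $\cA$. The claim follows by induction, first on the number of letters from $\cA$, then on the number of letters after the last of them.

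\medskip
\emph{Step 3: $N$ is effectively fine in $\bar E$.} The group $\bar E$ is the quotient of $N*W$ by the relators
\[
r_{a,\theta}=a\cdot\theta\cdot a\m\cdot(\theta\nu_a(\theta))\m\qquad(a\in\cA,\ \theta\ne1).
\]
Give their four letters the weights $\frac1{10},1,\frac1{10},\frac23$. Condition (1) of Lemma \ref{lem_weight} holds, and we check condition (2).

Suppose that an $N$-region has consecutive corners $a$ and $a\m$. They lie on different discs. Otherwise the arc between them would cut off a subpicture whose label is conjugate to a $W$-letter of the relator, and these letters survive under $\pi$. The two discs can then be merged into one disc labelled by some $r_{a,\theta}$, or into none, contrary to minimality. So an $N$-region has at least 20 corners.

A $W$-region has at least two corners, and its weight is at least 2 if it has three or more. If it has exactly two, and one of them is $\theta\nu_a(\theta)$, then the other is $\theta\m\nu_a(\theta\m)$ with the same $a$, and the two discs cancel. So both have weight 1.

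Hence $N$ embeds in $\bar E$ and the presentation is linear. To decide whether a word is trivial, list the finitely many combinatorial pictures with at most the allowed number of discs. Label each disc by a letter $a$ and an unknown $\theta\in\Theta$. The $N$-regions can be checked directly. The $W$-regions give equations in $\Theta$ and in $\Phi$. Applying $\nu$ to the former, we get a system over $\Phi$ in unknowns $\nu(\theta)\in\nu(\Theta)$, which is decidable. Lemma \ref{lem_osin} now applies.

\medskip
\emph{Step 4: the rope trick.} The subgroup $Z=\{\theta\in\Theta:\theta=\sigma(\theta)\text{ in }\bar E\}$ is decidable. So the double $D=\Theta*_Z\Theta'$ has solvable word problem. Embed it without distortion in a finitely presented group $K$ with solvable word problem. Both $D$ and its retract $\Theta$ are decidable in $K$.

Put $M_1=\bar E*_\Theta K$, and extend $\pi$ to a retraction $M_1\to K$. By definition of $Z$, there is a homomorphism $\iota:D\to M_1$ equal to $\sigma$ on $\Theta$ and to the identity on $\Theta'$. Since $\pi\iota$ is the inclusion $D\subset K$, the map $\iota$ is injective. Let $M$ be the amalgam of $M_1$ with a second copy $K_2$ of $K$ along $\iota(D)=D$. Two applications of Lemma \ref{lem_amalgam} show that $N$ is effectively fine in $M$.

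Finally, consider the finitely presented quotient of $E*K*K_2$ by the relations
\[
\theta=\theta_K,\qquad\theta'_K=\theta'_{K_2},\qquad\theta_{K_2}=\sigma(\theta),
\]
where $\theta$ ranges over a basis of $\Theta$. In it, every $z\in Z$ satisfies $z=z_K=z'_K=z'_{K_2}=z_{K_2}=\sigma(z)$. By \eqref{eq_noise}, each word of $\cP$ equals $z\sigma(z)\m$ in $E$ for some $z\in Z$, so it is trivial in this quotient. The quotient is therefore $M$.
\end{proof}

\section{Good pairs}

\subsection{Definition}

A \emph{base} $\cB=(M,A,\phi,H)$ consists of groups $M$ and $H$, a subgroup $A\subset M$, and an embedding $\phi:A\to M$, whose image we call $B$. Put
\[
\Gamma=\Gamma(\cB)=\grp{M,t\mid t\m at=\phi(a),\ a\in A}*H*\grp{\tau\mid\tau^2}.
\]
This group acts on a tree $T$ with two orbits of vertices, represented by $o$ and $x$ with stabilizers $M$ and $H$. The three orbits of edges are represented by $[o,to]$, $[o,x]$ and $[x,\tau x]$, with stabilizers $A$, $1$ and $\grp\tau$. The last edge is inverted.

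For a finite set $R$ of words, put $G_R=\Gamma/\ncl R$. We present this group on the generators $M\sqcup H\sqcup\{t,\tau\}$, by the tables, the relations displayed above, and $R$.

\begin{de}
The pair $(\cB,R)$ is \emph{good} if this presentation is linear and every non-trivial element of $\ncl R$ moves every vertex of $T$ by at least 3.
\end{de}

Goodness depends only on $\ncl R$. It implies that $M$ and $H$ embed in $G_R$ and that $t,\tau\neq1$ there. If $H$ is torsion-free, it also implies that $H$ is malnormal in $G_R$, by Lemma \ref{lem_osin}.

\begin{lemme}\label{lem_sentence}
From $R$ and $C$ one can compute a first-order sentence $\gamma_{R,C}$ about bases, with the letters of $R$ as constants, such that $(\cB,R)$ is good if and only if $\cB$ satisfies some $\gamma_{R,C}$. Moreover, $\gamma_{R,C}$ implies $\gamma_{R,C+1}$.
\end{lemme}

\begin{proof}
For words of a given length, having area at most $n$ is a first-order condition, since there are finitely many unlabelled diagrams to consider. So the hypothesis of Lemma \ref{lem_local} is first-order, as it only concerns words of length at most $n_0$. The elements of $\Gamma$ that move $o$ or $x$ by at most 2 are represented by words of length at most 5. By Britton's lemma, it is first-order to say that such a word is trivial in $\Gamma$ whenever its area is at most $10C$. Let $\gamma_{R,C}$ assert both conditions for some integer constant at most $C$.
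\end{proof}

We shall check goodness geometrically. Suppose that a quotient $G$ of $G_R$ acts on a connected simplicial graph $Y$. Suppose also that an equivariant map $T\to Y$ induces bijections on orbits of vertices and edges, and isomorphisms on their stabilizers. This map is then a covering, whose group is the kernel of $\Gamma\to G$. Each $r\in R$ defines a loop in $Y$, and we attach a 2-cell along each translate of each of these loops. We call $(G,Y)$ a \emph{realization} of $(\cB,R)$ if loops of length $\ell$ have area $O(\ell)$ in this complex.

\begin{lemme}
A pair is good if and only if it has a realization $(G,Y)$, and then $G=G_R$.
\end{lemme}

\begin{proof}
In a realization the complex is simply connected, so the kernel is $\ncl R$. The condition on displacements says exactly that $\ncl R$ acts freely and that $T/\ncl R$ is simplicial.

It remains to compare areas. Words project to paths in $Y$, and paths lift to words, with linear control of lengths. A van Kampen diagram projects to $Y$, and only its $R$-faces contribute area. Conversely, a disc diagram in $Y$ with $n$ faces and perimeter $\ell$ has $O(n+\ell)$ edges. Thicken each edge to boundedly many faces. Each vertex of degree $d$ becomes a relation of length $O(d)$ in $M$ or $H$, which we fill using the table. This gives a van Kampen diagram of area $O(n+\ell)$.
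\end{proof}

\subsection{Gluing along complete graphs}

Let $G'$ be the fundamental group of a finite graph of groups. Suppose that each vertex group acts on a connected simplicial graph. Suppose that each edge group acts on a non-empty finite complete graph, equivariantly embedded in the two adjacent graphs. Take a copy of the relevant graph, called a \emph{piece}, for each vertex of the Bass--Serre tree, and glue the pieces as its edges prescribe. We get a connected graph $Y'$ with an action of $G'$.

The pieces containing a given vertex or edge $c$ form a subtree, and the stabilizer of $c$ acts on it. The quotient graph of groups has a vertex for each orbit of cells of the vertex graphs that become equivalent to $c$. It has an edge for each such orbit in the complete graphs. This is how we compute stabilizers below.

\begin{lemme}\label{lem_glue}
The graph $Y'$ is simplicial. If the pieces carry 2-cells and satisfy a common linear isoperimetric inequality, then $Y'$ satisfies one too.
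\end{lemme}

\begin{proof}
If two vertices lie in two pieces, they lie in all the complete graphs in between. So each piece embeds as an induced subgraph, and $Y'$ is simplicial.

Suppose that an embedded cycle lies in no piece. By the Helly property of subtrees, two of its vertices have disjoint subtrees. One of the complete graphs then separates them, so the cycle has a chord.

Choose $C$ such that embedded cycles of length $\ell$ in pieces have area at most $C(\ell-2)$. A chord cuts a cycle into shorter ones with $\ell_1+\ell_2=\ell+2$. By induction, the same bound holds for all embedded cycles of $Y'$.
\end{proof}

\subsection{Extending a good pair}

In this subsection $(\cB,R)$ is good, with realization $(G,Y)$.

A base $\cB'=(M',A',\phi',H')$ is an \emph{enlargement} of $\cB$ if its groups contain those of $\cB$, the map $\phi'$ extends $\phi$, and $M,A',B'$ generate the amalgam $A'*_AM*_BB'$ in $M'$.

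\begin{prop}\label{prop_enlarge}
If $\cB'$ is an enlargement of $\cB$, then $(\cB',R)$ is good.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem_glue} to $G*_AA'$, where $A'$ acts trivially on a single edge glued to $[o,to]$. The stabilizer of this edge becomes $A'$, and that of $o$ becomes $A'*_AM*_BB'$. The other stabilizers do not change. Now amalgamate $M'$ over the stabilizer of $o$, and $H'$ over that of $x$, each acting on a single vertex. The result realizes $(\cB',R)$.
\end{proof}

The next proposition allows us to impose a prescribed form on a given element.

\begin{prop}\label{prop_path}
Let $g\in\Gamma$. Each of the following operations gives a good pair.
\begin{enumerate}
\item Let $(c,V)$ be $(t,M)$ or $(\tau,H)$, and let $k\ge3$. Replace $V$ by $V*F(f_0,\dots,f_k)$, and add the relation $g=f_0cf_1c\cdots cf_k$.
\item Suppose that $H$ is torsion-free and that $g\notin H\cup H\tau H$ in $G$.
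\begin{enumerate}
\item If no element of $G$ exchanges $x$ and $gx$, replace $H$ by $H*F(f_0,f_1)$, and add the relation $g=f_0\tau f_1$.
\item If $g'$ exchanges them, replace $H$ by $H*F(f_0)$, and add the relation $g'=f_0\tau f_0\m$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $v$ be the vertex $o$ or $x$ fixed by $V$. Form $\hat Y$ by attaching to $Y$ a free $G$-orbit of paths of length $k$, one of which joins $v$ to $gv$. This graph is simplicial since $k\ge3$. Close up that path by the path of $Y$ given by $g$, and attach 2-cells along the translates of the resulting loop. A linear inequality still holds, since new paths can be pushed into $Y$ at bounded cost.

Apply Lemma \ref{lem_glue} to $G'=G*F(z_1,\dots,z_k)$, with pieces $\hat Y$, where $z_j$ carries $[v,cv]$ to the $j$-th edge of the path. Edge stabilizers do not change. The graph of groups for the stabilizer of $v$ has a vertex $V$ with two loops, and $k-1$ trivial vertices, each joined to it by two edges. So this stabilizer is the free product of $V$ with the free group on
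\[
f_0=z_1,\qquad f_j=(z_jc)\m z_{j+1}\quad(0<j<k),\qquad f_k=(z_kc)\m g.
\]
These elements satisfy the new relation, and its loops bound the new 2-cells. We have obtained a realization.

(2) The vertices $x$ and $gx$ are distinct and not adjacent. Their common stabilizer is trivial because $H$ is malnormal. In case (a) the pair $\{x,gx\}$ has trivial stabilizer, so $\hat Y$ is simplicial for $k=1$, and the proof of (1) applies.

In case (b), $g'$ is an involution and generates the stabilizer of the pair. Form $\hat Y$ by adding the orbit of an edge $[x,gx]$, with 2-cells as before. Apply Lemma \ref{lem_glue} to $\grp{G,f_0\mid f_0\tau f_0\m=g'}$, where $f_0$ carries $[x,\tau x]$ to $[x,gx]$. The stabilizer of this edge still has order 2. The graph of groups for the stabilizer of $x$ is a single loop with trivial edge group, so this stabilizer is $H*\grp{f_0}$.
\end{proof}

Our last operation makes a relation of $G$ follow from relations in the base.

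For $m$ a positive multiple of 3, define a triangulated disc $\Delta_m$ as follows. Its boundary vertices $y_1,\dots,y_m$ are in clockwise order, and $y_i$ has colour $i$ modulo 3. Inside lies a cycle $y'_1,\dots,y'_m$, where $y'_i$ has colour $i+2$ and is joined to $y_i$ and $y_{i+1}$. To triangulate the inner polygon, cut off all its vertices of colour 0 but one, and join the remaining one to all the vertices that are left.

Adjacent vertices have different colours. Orient each edge from colour $j$ to colour $j+1$. Triangles are then cyclically oriented. Every vertex has degree at least 4, and its edges are alternately incoming and outgoing.

Let $r=ts_1ts_2\cdots ts_m$ with $s_i\in M$. Take letters $\alpha_\eps,\beta_\eps$ for each edge $\eps$ of $\Delta_m$. For a vertex $v$, define the cyclic word $w_v$ by turning clockwise around $v$. Write $\alpha_\eps$ when crossing an outgoing edge and $\beta_\eps\m$ when crossing an incoming one. If $v=y_i$, write $s_i$ when passing outside the disc.

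Thicken the edges of $\Delta_m$ to rectangles and its vertices to polygons. The result is a van Kampen diagram which shows that
\begin{equation}\label{eq_disc}
\text{the relations }\ t^3=1,\quad t\m\alpha_\eps t=\beta_\eps,\quad w_v=1\ \text{ imply }\ r=1.
\end{equation}

\begin{prop}\label{prop_disc}
Suppose that $t^3\in R$ and that $r=1$ in $G$. Put
\[
M'=\bigl(M*F(\alpha_\eps,\beta_\eps)\bigr)/\ncl{w_v},\qquad A'=A*F(\alpha_\eps),\qquad\phi'(\alpha_\eps)=\beta_\eps,
\]
where $\eps$ and $v$ range over all edges and vertices, and $\phi'$ extends $\phi$. Then $\cB'=(M',A',\phi',H)$ is a base, and $(\cB',R)$ is good.
\end{prop}

\begin{proof}
Put $g_i=ts_1\cdots ts_i$, so that $g_0=g_m=1$ in $G$. Form $\hat Y$ by attaching to $Y$ a free $G$-orbit of copies of $\Delta_m$, sending $y_i$ to $g_io$ in one copy. An interior vertex has at most two boundary neighbours, and these are adjacent. No interior edge joins two boundary vertices. So $\hat Y$ is simplicial. With the triangles as extra 2-cells it satisfies a linear inequality, since paths in $\Delta_m$ can be pushed to the boundary at bounded cost.

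Apply Lemma \ref{lem_glue} to $G'=G*F(z_\delta)$, with one letter for each triangle $\delta$ of $\Delta_m$. The letter $z_\delta$ carries the oriented triangle $(o,to,t^2o)$ to $\delta$. In $Y'$, the new 2-cells are bounded by translates of the loop of $t^3$.

To each side of each edge $\eps$ we assign an element that carries $[o,to]$ to $\eps$. On the side of a triangle $\delta$, take the one in $z_\delta\grp t$. On the outer side of $[y_{i-1},y_i]$, take $g_{i-1}$. If $\lambda_\eps$ and $\mu_\eps$ are assigned to the left and right sides, put
\[
\alpha_\eps=\lambda_\eps\m\mu_\eps,\qquad\beta_\eps=t\m\alpha_\eps t=(\lambda_\eps t)\m(\mu_\eps t).
\]
At a corner of a triangle, the element $z$ of the outgoing edge is the element of the incoming edge multiplied by $t$. So each letter $\alpha_\eps$ or $\beta_\eps\m$ of $w_v$ has the form $z\m z'$, where $z,z'$ belong to the two corners that it separates. Outside $y_i$, the two elements involved are $g_{i-1}t$ and $g_i=g_{i-1}ts_i$. Hence $w_v$ telescopes to 1.

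The graph of groups for the stabilizer of $[o,to]$ has a vertex $A$, with a loop for each boundary edge of $\Delta_m$. It also has a trivial vertex for each interior edge, joined to $A$ by two edges. So this stabilizer is $A*F(\alpha_\eps)=A'$.

The graph of groups for the stabilizer of $o$ has a vertex $M$ and a trivial vertex for each interior vertex of $\Delta_m$. It has one edge for each corner of a triangle, joining $M$ to the vertex of that corner, or forming a loop if the corner is on the boundary. So this stabilizer is the free product of $M$ with a free group. A basis of the latter is obtained from the letters $\alpha_\eps,\beta_\eps$ by omitting one from each $w_v$. Each of these letters occurs in exactly one $w_v$, so the stabilizer is $M'$.

The other stabilizers do not change, and $(G',Y')$ realizes $(\cB',R)$.
\end{proof}

\section{Getting a finite presentation}

Fix a finitely generated group $\Lambda$ with solvable word problem, and a non-cyclic torsion-free hyperbolic group $H=\grp{h_1,h_2}$.

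\subsection{A group for all programs}

Let $A$, $B$ and $S$ be free of rank 2, and let $\phi:A\to B$ match their bases. With $A=F(a,b)$, define the \emph{names}
\[
\alpha_j=ba^{100j+1}ba^{100j+2}\cdots ba^{100j+100}b,\qquad\beta_j=\phi(\alpha_j)\qquad(j\ge0).
\]
Each block $ba^kb$ occurs at most once in the whole list of the $\alpha_j$.

\begin{lemme}\label{lem_names}
A non-trivial element of $A*F(\xi_1,\dots,\xi_k)$ remains non-trivial in $A$ when the $\xi_i$ are replaced by distinct names $\alpha_j$, provided each $j$ is at least the total length of the coefficients.
\end{lemme}

\begin{proof}
In a product $\alpha_j^{\pm1}g\alpha_{j'}^{\pm1}$, the coefficient $g$ is shorter than a block. If a whole block of one name cancels against the other name, then $j=j'$, the signs are opposite, and $g=1$. This does not happen in a reduced word. So the middle block of each name survives.
\end{proof}

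Call $r=ts_1\cdots ts_m$ \emph{admissible} if $m$ is a positive multiple of 3 and each $s_i$ is $1$, a basis element of $S$, or the inverse of one.

Number the Turing machines. Suppose that machine $e$, on input $n$, halts after exactly $d$ steps with output $(r,L)$, where $r$ is admissible and $L$ is an integer. We call $(n,d,r,L)$ a \emph{record} of $e$. To each edge $\eps$ of $\Delta_m$ assign the index $j=j(n,d,r,L,\eps)\ge L$, by a fixed computable injection with decidable image. Substituting $\alpha_j,\beta_j$ for $\alpha_\eps,\beta_\eps$ turns the words $w_v$ into elements of $A*B*S$. Let $N_e$ be the quotient of $A*B*S$ by these elements, for all records of $e$.

Each name occurs at most once among these relators. A piece contains no whole block, so the relators satisfy $C'(1/6)$ in the free group $A*B*S$. Given $j$, one finds out whether and where its names are used by running machine $e$ for $d$ steps. So the relators of any given length can be computed, and Dehn's algorithm solves the word problem in $N_e$, uniformly in $e$.

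\begin{lemme}\label{lem_Ne}
If $e$ has finitely many records, then $A,B,S$ embed in $N_e$. The presentation $\grp{A\sqcup B\sqcup S\mid\text{tables},w_v}$ is linear, with a constant computable from the lengths of the recorded words.
\end{lemme}

\begin{proof}
Apply Lemma \ref{lem_weight}, with weight 0 on names and weight 1 on non-trivial letters of $S$. Every relator contains at least four names. An $S$-region has at least two corners. The names are free by Lemma \ref{lem_names}, so an $A$- or $B$-region missing the boundary has two consecutive corners bearing a name and its inverse. Their discs cancel, so no such region occurs in a minimal picture.
\end{proof}

Apply Theorem \ref{thm_higman} to $\Lambda$ and all the $N_e$. This gives a finitely presented group $M$, which is fixed from now on. Let $A_e,B_e,S_e\subset N_e\subset M$ be the images of $A,B,S$. Put
\[
\Gamma_e=\grp{M,t\mid t\m at=\phi(a),\ a\in\text{a basis of }A_e}*H*\grp{\tau\mid\tau^2}.
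\]
This group is finitely presented. When $e$ has finitely many records, $\cB_e=(M,A_e,\phi,H)$ is a base and $\Gamma_e=\Gamma(\cB_e)$.

\subsection{First-order theories}

We say that $e$ \emph{stops at $n$} if machine $e$ produces records on inputs $0,\dots,n-1$ and halts on no other input.

Suppose that the records on these $n$ inputs are known. We define a recursively enumerable theory $\cT(e,n)$, which describes what would be true if $e$ stopped at $n$. Its models consist of groups $M^*$ and $H^*$, subgroups $A^*,B^*,S^*\subset N^*\subset M^*$, and an isomorphism $\phi:A^*\to B^*$. There are constants for the generators of $M$ and $H$. The remaining axioms are as follows.
\begin{enumerate}
\item[(a)] All true equations and inequations between words in the constants hold. The generators of $A_e,B_e,S_e$ lie in $A^*,B^*,S^*$, and $\phi$ has the given values on those of $A_e$.
\item[(b)] For each equation over $M$, an unknown that is isolated in a solution in $N^*$ takes its value in the finite subset of $N_e$ computed by Theorem \ref{thm_higman}.
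\item[(c)] The relators $w_v$ of the $n$ records hold. For each $\ell$, every trivial word of length $\ell$ in $A^*\sqcup B^*\sqcup S^*$ has area at most $C\ell$ with respect to these relators and the tables. Here $C$ is given by Lemma \ref{lem_Ne}.
\end{enumerate}
For an admissible word $r$, we also define $\cT(e,n,r)$. It has an extra constant $\xi_\eps\in A^*$ for each edge of $\Delta_m$. In (c) we include the words $w_v$ of $r$, written with $\xi_\eps$ and $\phi(\xi_\eps)$, and we use the constant for all $n+1$ words. We also add:
\begin{enumerate}
\item[(d)] Every non-trivial element of $A_e*F(\xi_\eps)$ is non-trivial in $A^*$.
\end{enumerate}

\begin{rque}\label{rem_sound}
If $e$ stops at $n$, the actual groups $M,H,N_e,A_e,B_e,S_e$ satisfy $\cT(e,n)$. Suppose instead that $e$ stops at $n+1$, with last output $(r,L)$, and interpret the $\xi_\eps$ as the names of that record. Then the actual groups satisfy axioms (a), (b) and (c) of $\cT(e,n,r)$. By Lemma \ref{lem_names}, they also satisfy any given finite set of axioms (d), once $L$ exceeds a bound computable from that set.
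\end{rque}

\begin{lemme}\label{lem_models}
Suppose that $e$ stops at $n$ and that $(\cB_e,R)$ is good.
\begin{enumerate}
\item The theory $\cT(e,n)$ proves some $\gamma_{R,C}$.
\item If $t^3\in R$ and $r\in\ncl R$ is admissible, then $\cT(e,n,r)$ proves some $\gamma_{R,C}$.
\item In Proposition \ref{prop_path}, one gets a good pair over the unchanged base $\cB_e$ by replacing the $f_i$ with suitable elements of $S_e$ (when $c=t$) or of $H$ (otherwise). In $H$, they can be taken conjugate to any given $h\ne1$.
\end{enumerate}
\end{lemme}

\begin{proof}
Consider a model of either theory. By (a), it contains $M$ and $H$. Axiom (b) for equations with one unknown gives $M\cap N^*=N_e$.

We claim that $M$ and $N^*$ generate $M*_{N_e}N^*$. If not, there is a relation $x_1m_1\cdots x_km_k=1$ with $x_i\in N^*\setminus N_e$ and $m_i\in M\setminus N_e$. By (b), $x_1$ is not isolated. Choose $i<j$ with $x_i,x_j$ in the same coset of $N^*$ and $j-i$ minimal. Since $m_i\notin N^*$, we have $j>i+1$. The element $y=m_ix_{i+1}\cdots m_{j-1}$ lies in $N^*$, and $x_{i+1}$ is isolated in the equation $y\m m_ix_{i+1}\cdots m_{j-1}$. This contradicts (b) and proves the claim.

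So $M$ and $P=\grp{A^*,B^*,S^*}$ generate $M*_{N_e}P$. By (c), $P$ is the quotient of $A^**B^**S^*$ by the listed relators. Those of the $n$ records already hold in $M$. Therefore:
\begin{enumerate}
\item[$(*)$] the subgroup $\grp{M,P}$ is obtained from $M*A^**B^**S^*$ by identifying the two copies of each of $A_e,B_e,S_e$ and, for $\cT(e,n,r)$, by imposing the words $w_v$ of $r$.
\end{enumerate}

(1) By $(*)$, every model of $\cT(e,n)$ is an enlargement of $\cB_e$. By Proposition \ref{prop_enlarge} and Lemma \ref{lem_sentence}, it satisfies some $\gamma_{R,C}$. By compactness one $C$ serves for all models, and G\"odel's completeness theorem provides a proof.

(2) Let $\cB'$ be the base given by Proposition \ref{prop_disc}. By (d), we can identify $A'$ and $B'$ with subgroups of $A^*$ and $B^*$. Then $(*)$ says that $\grp{M,P}$ is the amalgam of $M'$ with $A^*,B^*,S^*$ over $A',B',S_e$. So every model is an enlargement of $\cB'$, and we conclude as in (1).

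(3) Take a non-principal ultrapower of the actual groups. It is a model of $\cT(e,n)$. A non-cyclic torsion-free hyperbolic group $V$ satisfies no mixed identity, so its ultrapower contains $V*F(f_0,\dots,f_k)$ for every $k$ \cite{HO}. Apply this to $V=S_e$ or $V=H$. For $V=H$ we may replace $f_i$ by $f_i\m hf_i$, since these elements are again free over $H$.

By $(*)$, the ultrapower is an enlargement of the base given by Proposition \ref{prop_path}. So it satisfies some $\gamma_{R',C}$, where $R'$ includes the new relation. By \L o\'s's theorem, this sentence holds for some actual values of the $f_i$.
\end{proof}

\subsection{Construction}

\begin{te}\label{thm_main}
Let $\Lambda$ be a finitely generated group with solvable word problem, and let $H$ be a non-cyclic, 2-generated, torsion-free hyperbolic group. There is a finitely presented, simple, 2-generated group $G$ containing $\Lambda$ which acts sharply 2-transitively with point stabilizer $H$. If $H$ has property (T), then so does $G$.
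\end{te}

Theorems \ref{thm_fp} and \ref{thm_embed} follow by taking $H$ with property (T). As in \cite{AG}, one can use a common non-elementary torsion-free hyperbolic quotient \cite{Ols} of $F_2$ and of a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. The characteristic is 2 because $H$ contains no involution.

The theorem rests on the following proposition. Put $r_H=h_2\m\tau h_1\tau h_1^2\tau\cdots h_1^{20}\tau$.

\begin{prop}\label{prop_main}
There are an index $e$ and a finite set $R_0\supset\{t^3,r_H\}$ with the following properties. The groups $M$ and $H$ embed in $G=\Gamma_e/\ncl{R_0}$, the elements $t$ and $\tau$ are non-trivial in $G$, and:
\begin{enumerate}
\item[(i)] every $g\in G$ lies in $H\cup H\tau H$;
\item[(ii)] $\tau h\tau\in H\tau H$ for every $h\in H\setminus\{1\}$;
\item[(iii)] $h_i\in\ncl h$ for $i=1,2$ and every $h\in H\setminus\{1\}$.
\end{enumerate}
\end{prop}

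\begin{proof}[Proof of Theorem \ref{thm_main}]
The group $G$ is finitely presented and contains $\Lambda$. It is generated by $h_1$ and $\tau$, by (i) and the relator $r_H$. Since $H$ is torsion-free, $\tau\notin H$. So the action on $G/H$ is 2-transitive by (i), and $H\cap\tau H\tau=1$ by (ii). The action is therefore sharply 2-transitive.

A non-trivial normal subgroup $Q$ is transitive. If $Q\cap H\ne1$, then $Q$ contains $H$ by (iii), so $Q=G$. Otherwise $Q$ acts regularly, and its non-trivial elements are all conjugate under $H$. But $G/Q\simeq H$ is torsion-free, so $Q$ contains $\tau$ and $t$, which have orders 2 and 3. Hence $G$ is simple.

Suppose that $H$ has property (T), and let $G$ act isometrically on a Hilbert space. A point fixed by $H$ has a bounded $G$-orbit by (i), so $G$ has a fixed point. By the Delorme--Guichardet theorem, $G$ has property (T).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_main}]
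Enumerate the instances of (i), (ii) and (iii), one for each word $g$ or each choice of $h$ and $i$, and call them \emph{requirements}. A requirement that holds in a finitely presented quotient of $\Gamma_e$ has a finite witness, and it passes to further quotients.

Consider the following program, with parameter $e$ and input $n$.
\begin{enumerate}
\item Search for a set $R_0$ and a proof of some $\gamma_{R_0,C}$ from $\cT(e,0)$. The set must consist of $t^3$, $r_H$ and, for each generator $y$ of $\Gamma_e$, a relation $y=f_0tf_1tf_2tf_3$ with $f_i\in S_e$. This search does not depend on $n$.
\item Run machine $e$ on inputs $0,\dots,n-1$. Loop forever unless it produces records. Let $r_0,\dots,r_{n-1}$ be the recorded words, and put $R_n=R_0\cup\{r_0,\dots,r_{n-1}\}$.
\item Examine the first $n$ terms of a fixed enumeration of the words that are trivial in $\Gamma_e/\ncl{R_0}$. Loop forever if one of them is $t$, $\tau$, or a word in the generators of $M$ or of $H$ that is non-trivial in that group.
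\item Search for an admissible word $r$, a witness for the $n$-th requirement modulo $R_n\cup\{r\}$, and a proof of some $\gamma_{R_n\cup\{r\},C}$ from $\cT(e,n,r)$.
\item Output $(r,L)$, where $L$ is the bound of Remark \ref{rem_sound} for the axioms (d) used in this proof.
\end{enumerate}
By Kleene's recursion theorem, there is an $e$ such that machine $e$ computes the same partial function as this program with parameter $e$. Fix such an $e$.

We show that this function is total. If it is not, then by step 2, $e$ stops at some $n$. We shall see that the program halts on input $n$, which is absurd.

\medskip
\emph{Step 1 terminates.} This is clear if $n>0$. If $n=0$, then $N_e=A*B*S$, so $\cB_e$ is an enlargement of the base with $M=A=1$.

The pair formed by the latter base and $\{t^3,r_H\}$ is good. Indeed, $r_H$ has length 42 and pieces of length at most 3 in $H*\grp\tau$. By Greendlinger's lemma for free products \cite[Theorem V.9.3]{LS}, the corresponding quotient of the tree of $H*\grp\tau$ is simplicial and satisfies a linear inequality. A realization is obtained by gluing copies of this graph, edges and triangles along vertices, as in Lemma \ref{lem_glue}.

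By Proposition \ref{prop_enlarge}, $(\cB_e,\{t^3,r_H\})$ is good. Apply Lemma \ref{lem_models}(3) once for each generator $y$, with $c=t$ and $k=3$. This gives a good pair $(\cB_e,R_0)$ of the required form, and Lemma \ref{lem_models}(1) provides the proof.

\medskip
\emph{The pair $(\cB_e,R_n)$ is good.} Consider the proof found in step 1 if $n=0$, or in step 4 on input $n-1$ if $n>0$. Its conclusion is some $\gamma_{R_n,C}$. Since $e$ stops at $n$, Remark \ref{rem_sound} shows that all the axioms it uses hold in the actual groups. In particular $M$, $H$, $t$ and $\tau$ survive modulo $R_n$, so the program passes step 3.

\medskip
\emph{Step 4 terminates.} By Lemma \ref{lem_models}(3), the $n$-th requirement can be met by adding one relator and keeping the pair good.
\begin{itemize}
\item If it already holds, add $t^3$.
\item For (i), use Proposition \ref{prop_path}(2). In case (b) we have $g'\in gH$, so in both cases $g\in H\tau H$ afterwards.
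\item For (ii), do the same with $g=\tau h\tau$, which is not in $H$ by malnormality.
\item For (iii), use Proposition \ref{prop_path}(1) with $g=h_i$, $c=\tau$ and $k=4$, taking the $f_j$ conjugate to $h$.
\end{itemize}
Modulo $R_0$, the new relator equals a word in $t$ and $S_e$ whose exponent sum in $t$ is divisible by 3. Since $t\m=t^2$ and $s=t\cdot t\cdot ts$, it equals an admissible word $r$. So $(\cB_e,R_n\cup\{r\})$ is good, and Lemma \ref{lem_models}(2) provides the required proof. Thus the program halts on input $n$, a contradiction.

\medskip
The function is therefore total. Step 3 never loops, so $M$ and $H$ embed in $G=\Gamma_e/\ncl{R_0}$, and $t,\tau\ne1$. For each $n$, the words $w_v$ of the $n$-th record are trivial in $N_e\subset M$. By \eqref{eq_disc}, $r_n=1$ in $G$. So $G$ is also the quotient of $\Gamma_e$ by each $R_n$, and it meets every requirement by step 4.
\end{proof}

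\section{Near-fields with finitely generated multiplicative group}

We construct an infinite $\bbF_p$-vector space $V$ with a linear action of $F(a,b)$ such that $\bbF_p^*\times F(a,b)$ acts freely and transitively on $V\setminus\{0\}$. The semidirect product of $V$ with this group is then finitely generated and sharply 2-transitive of characteristic $p$. It is the affine group of a near-field \cite{Ker}, which proves Theorem \ref{thm_nearfield}. For related constructions of modules over free groups, see \cite{BO}.

A \emph{partial module} is a finite $\bbF_p$-vector space $U$ with two isomorphisms $a,b$ between subspaces. A \emph{trajectory} is a sequence of non-zero vectors obtained by successively applying the letters of a reduced word in $a^{\pm1},b^{\pm1}$. We call $U$ \emph{acyclic} if trajectories have bounded length. Since $U$ is finite, this means that there is no bi-infinite trajectory. In that case no trajectory of positive length joins a vector to one of its multiples, as one sees by cyclically reducing its word. Two non-zero vectors are \emph{linked} if a trajectory, possibly of length 0, joins one to a multiple of the other. This is an equivalence relation.

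\begin{lemme}\label{lem_module}
An acyclic partial module $U$ has an acyclic extension in which a given letter is defined on a given vector. It also has one in which two given non-zero vectors are linked.
\end{lemme}

\begin{proof}
If a letter $c$ is undefined on $u$, let it send $u$ to a new basis vector. Only $c\m$ can be applied to a vector outside $U$, so such a vector can only be an end of a trajectory. This proves the first assertion.

For the second, suppose that the vectors are not linked. Following maximal trajectories, we replace them by vectors $u,v$, on each of which at least three letters are undefined. Choose distinct letters $c,c'$, undefined on $u,v$ respectively.

Take a reduced word $w=w_1\cdots w_m$ with $w_1=c$ and $w_m=c'^{-1}$, such that no word of length at least $m/10$ occurs at two different positions in the pair $w,w\m$. We also require $m/2$ to exceed the lengths of all trajectories of $U$. A long name $\alpha_j$, adjusted at its ends, has these properties. Add basis vectors $e_1,\dots,e_{m-1}$, put $e_0=u$ and $e_m=v$, and let $w_j$ send $e_{j-1}$ to $e_j$. This defines a partial module in which $u$ and $v$ are linked.

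Suppose that it has a bi-infinite trajectory. Write each term as a vector of $U$ plus a combination of $e_1,\dots,e_{m-1}$. At each step, every non-zero coefficient moves to a neighbouring position. It never turns back, since the word is reduced. So it makes a \emph{passage} of $m$ steps from $u$ to $v$ or from $v$ to $u$, during which the word reads $w$ or $w\m$.

By the choice of $w$, two passages overlap for fewer than $m/10$ steps. During the middle three quarters of a passage there is therefore no other one, and the component in $U$ follows the old maps. This component must be zero. Hence the trajectory consists of multiples of the $e_j$ throughout the passage.

Since $U$ is acyclic, passages recur. Between two consecutive ones lies a trajectory of $U$ whose ends are multiples of $u$ or $v$. As $u$ and $v$ are not linked in $U$, its ends are multiples of the same vector, so it has length 0. The second passage then reverses the first, and the word is not reduced. This contradiction proves the lemma.
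\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_nearfield}]
Start with $U=\bbF_p$, where $a$ and $b$ are defined only on $0$. Apply Lemma \ref{lem_module} repeatedly, so that each vector eventually lies in the domain of each letter and any two non-zero vectors are eventually linked. On the union $V$, the maps $a$ and $b$ are automorphisms. The action of $\bbF_p^*\times F(a,b)$ on $V\setminus\{0\}$ is transitive by construction, and it is free because every stage is acyclic.
\end{proof}

\end{document}
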